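\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{COST}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\expand}{\textsc{Expand}}

\title{One Light Server Makes Weighted $k$-Server\\ Non-Elementary on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The weighted $k$-server problem, due to Fiat and Ricklin, is the variant of the $k$-server problem in which a move costs the distance traveled times the weight of the server. With equal weights, the competitive ratio is $k$. With arbitrary weights, the best published lower bounds are doubly exponential in $k$ for deterministic algorithms and singly exponential for randomized ones. Both use $k$ different weights.

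We prove that no elementary function of $k$ bounds the competitive ratio: it is at least a tower of twos of height $k-O(1)$. This holds for randomized algorithms against an oblivious adversary, on the real line, and when all servers except one have the same weight.
\end{abstract}

\section{Introduction}

In the weighted $k$-server problem of Fiat and Ricklin~\cite{FR94}, $k$ servers with positive weights are located in a metric space. Requests to points arrive one at a time, and an online algorithm must bring a server to each requested point before it sees the next one. Moving a server costs its weight times the distance. An algorithm that ignores the weights loses at most the ratio between the largest and the smallest weight. The question is what can be guaranteed as a function of $k$ alone.

The neighboring problems have recently seen much progress. For equal weights, Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} proved that the deterministic competitive ratio is $k$, and a randomized $O(\log^2k)$ bound was announced in~\cite{OAI26}. For the $k$-taxi problem, Coester and Poon~\cite{CP26} found a competitive algorithm for $k=3$ on general metrics, and Coester, Huang and Poon~\cite{CHP26} then obtained the ratio $2^{O(k)}$ for all $k$. The paper~\cite{CP26} closes by naming the weighted and the generalized $k$-server problem as further targets.

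For weighted servers, the published algorithms need either $k=2$~\cite{SS06,Sit14} or a uniform metric. On uniform metrics, the deterministic ratio is doubly exponential in $k$~\cite{FR94,BEK17}, and the randomized ratio lies between $\Omega(2^k)$~\cite{AC21} and $\exp(O(k^2))$~\cite{BMC26}. The doubly exponential behavior needs many different weights: with only two weights, the deterministic ratio on uniform metrics is at most $\exp(\mathrm{poly}(k))$~\cite{BEK17}. We know of no published lower bound on any other metric that grows faster than those for uniform metrics.

These results leave room for the hope that bounds of a similar order hold on all metrics, at least when there are only two weights. We show that this fails already on the line, and that changing the weight of a single server is enough. Let $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$.

\begin{theorem}\label{thm:main}
Let $k\ge4$ and let $\beta>0$ be sufficiently small in terms of $k$. Consider the weighted $k$-server problem on the real line with one server of weight $\beta$ and $k-1$ servers of weight $1$. Every randomized online algorithm has competitive ratio at least $\tow(k-4)/50$ against an oblivious adversary.
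\end{theorem}

The proof gives a ratio above $2^{120}$ already for $k=8$. It also applies to any other split into light and heavy servers, and each additional heavy server contributes one more exponentiation. Let $\varphi(w)=2^{w-1}$, and let $\varphi^{j}$ be its $j$-fold iterate.

\begin{theorem}\label{thm:classes}
Let $a\ge2$ and $b\ge1$, and let $\beta>0$ be sufficiently small in terms of $a$ and $b$. With $a$ servers of weight $\beta$ and $b$ servers of weight $1$ on the real line, every randomized online algorithm has competitive ratio at least $\varphi^{b-1}(a+1)/100$.
\end{theorem}

For instance, three heavy servers force a ratio that is doubly exponential in the number of light ones. The only role of the light server in Theorem~\ref{thm:main} is to offer the other servers a choice between two points. If such a choice is built into the requests, no weights are needed.

\begin{theorem}\label{thm:pairs}
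Consider $k\ge3$ identical servers on the real line, where each request is a set of at most two points and a server must be brought to one of them. Every randomized online algorithm has competitive ratio at least $\tow(k-3)/50$.
\end{theorem}

\subsection*{Additional Related Work}

In the generalized $k$-server problem~\cite{KT04,SS06}, each server has its own metric space, and a request names one point in each space. When all spaces are lines, this is the $k$-dimensional CNN problem. It contains the weighted problem on the line, so Theorem~\ref{thm:main} applies to it.

The problem of Theorem~\ref{thm:pairs} was studied by Feuerstein~\cite{Feu98} and by Chiplunkar and Vishwanathan~\cite{CV15}, whose lower bounds for two-point requests are polynomial in $k$. With one server and requests of $w$ points, one obtains set chasing, which is equivalent to layered graph traversal~\cite{FFKRRV98}. Its competitive ratio is $\Theta(2^w)$ for deterministic algorithms~\cite{CT26} and $\Theta(w^2)$ for randomized ones~\cite{BCR22,BCR23}.

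Our construction borrows three ideas. Using a very light server to present a heavy one with a choice of points goes back to the work on two weighted servers~\cite{KT04,CS04}. Nested phases, in which cheaper servers force a more expensive one onto a set of candidates, underlie the lower bounds of~\cite{FR94,BEK17,AC21}. Lemma~\ref{lem:top} adapts to the line the recursive lower bounds for set chasing in~\cite{Ram95,BCR23}, including the option of paying to escape that is used in~\cite{BCR23}. Our contribution is a gadget that lets one server increase the number of candidates exponentially, and a way of stacking such gadgets with servers of equal weight. The proofs below use no external results.

\section{Preliminaries}

All points lie on the real line. For a request sequence, let $\cost$ and $\OPT$ denote the costs of the online algorithm and of an optimal offline solution. A randomized algorithm is $\rho$-competitive if $\E[\cost]\le\rho\cdot\OPT+c$ for every fixed sequence, where $c$ does not depend on the sequence. The initial configuration is arbitrary. Servers of weight $1$ are called \emph{heavy}, and servers of weight $\beta$ are called \emph{light}.

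An algorithm is \emph{lazy} if, on each request, it moves one server to the requested point (possibly by distance zero) and leaves the others in place. Any move can be postponed until the server in question next serves a request. This can be done online and, by the triangle inequality, does not increase the cost. We therefore assume that online algorithms are lazy. We describe offline solutions without this restriction.

\paragraph{Routes and Tours.} Let $A\subset\R$ be finite. A \emph{route} of $q$ servers in $A$ is a sequence $x_1,\dots,x_n\in A^q$, and its \emph{length} is $\sum_t\|x_{t+1}-x_t\|_1$. It \emph{visits} a set $L$ at step $t$ if some coordinate of $x_t$ lies in $L$. It visits $L_1,\dots,L_n$ if it visits $L_t$ at step $t$ for every $t$. A \emph{tour} from $x_0$ is a route with $x_0$ added at both ends.

\paragraph{Gadgets.} A \emph{$(q,w,w')$-gadget} with \emph{price} $\eps>0$ and \emph{penalty} $\Lambda>0$ consists of
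\begin{itemize}
\item a finite set $A\subset\R$ with $q$ distinct \emph{home points}, and
\item a sequence of pairs $(L_1,u_1),\dots,(L_n,u_n)$, where $L_t\subseteq A$ has exactly $w-1$ points and $u_t\in\{1,\dots,w'\}$ is a \emph{label}.
\end{itemize}
It must have the following two properties.
\begin{description}
\item[(G1)] For every label $u$, there is a tour of $q$ servers from the home points, of length at most $\eps$, that visits $L_t$ at step $t$ whenever $u_t\ne u$.
\item[(G2)] Every route of at most $q$ servers in $A$ that visits $L_1,\dots,L_n$ has length at least $\Lambda$.
\end{description}
Thus the sequence is expensive, but it becomes cheap when the sets of any single label may be skipped.

\paragraph{Set Chasing with a Fee.} In this game, a player starts at a point of a finite set $Z\subset\R$ and is shown subsets $S_1,S_2,\dots$ of $Z$ one by one. On seeing $S_t$, it either moves to a point of $S_t$ and pays the distance, or \emph{quits} and pays a fixed fee. Quitting ends the game.

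\section{A Lower Bound for Weighted $k$-Server on the Line}

We construct a finite subset of the line and a distribution over request sequences on it. The sequences consist of independent phases. In each phase, the expected cost of any deterministic algorithm exceeds that of the optimum by the claimed factor.

\subsection{Overview}

A \emph{clause} is a set of points, read as the demand that a heavy server be on one of them. Its \emph{width} is its size. We say that a block of requests enforces a clause if the block is almost free when a heavy server rests on the clause, and very expensive when no heavy server ever touches the clause.

With $a$ light servers, a clause of width $a+1$ is enforced by requesting its points cyclically many times. If a heavy server covers one point, the light servers cover the rest. Otherwise they have to keep moving.

Suppose that we can enforce clauses of width $w$, and that we have a $(q,w,w')$-gadget. We place the gadget far from all other points and give it $q$ heavy servers. To enforce a clause $\{p_1,\dots,p_{w'}\}$, we enforce the clauses
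\[
L_1\cup\{p_{u_1}\},\quad L_2\cup\{p_{u_2}\},\quad\dots,\quad L_n\cup\{p_{u_n}\}
\]
one after the other. Each has width $w$. A server resting on $p_u$ excuses the gadget's servers from the sets with label $u$, and (G1) applies. If no point $p_u$ is covered, they must visit all the sets, and (G2) applies.

The main step is to construct $(1,w,2^{w-1})$-gadgets. Stacking them exponentiates the width once per server. The last heavy server is then made to chase sets of the final width $N$, which costs an online algorithm $\Omega(N)$ times the optimum.

\subsection{Intuition}

To see why the width can grow exponentially, take a Cantor-like set whose clusters form a binary tree of depth $d$, with rapidly shrinking scales. The labels are the $2^d$ leaves. The set with label $u$ contains one point from each of the $d$ clusters that branch off the path to $u$. The labels are presented recursively: we alternate many times between a complete pass through the left half and a complete pass through the right half.

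A server that may skip the label $u$ stays close to the leaf $u$. Whenever the current label leaves the path to $u$, the server can wait at a fixed point of its own branch. It never has to cross between the two halves that are currently alternating. A server that may skip nothing has no such refuge. The current label follows it down the tree until it changes sides at some scale, and the repetitions make this expensive at every scale. Hence sets of only $d$ points distinguish $2^d$ ways of being excused. Appendix~\ref{sec:example} shows the case $d=2$.

Next, consider why equal weights suffice. In the constructions for uniform metrics, each level needs a server that is much lighter than those above it, because this server must travel between their candidate points. The servers of our gadgets never go to the points $p_u$. They only make small moves inside their own gadget, and we make these moves cheap by shrinking the gadget. All long trips are left to the light servers.

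Two difficulties remain. First, $\varphi(2)=2$, so the exponentiation does not get started from the width that one light server provides. A separate gadget with two servers takes us from width $2$ to width $3$.

Second, an online algorithm could disable a gadget by moving an extra heavy server into it. We therefore begin each phase by requesting $k$ home points cyclically, which is free for the offline solution. This forces the intended distribution of servers over the gadgets. The gadgets are so far apart that changing this distribution later costs more than the bound we want to prove for the entire phase.

\subsection{Description of the Construction}\label{sec:construction}

We need the following two lemmas, which are proved in Section~\ref{sec:analysis}.

\begin{lemma}\label{lem:gadgets}
For all $\eps,\Lambda>0$, the following gadgets exist with price $\eps$ and penalty $\Lambda$:
\begin{enumerate}
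\item a $(2,2,3)$-gadget;
\item a $(1,w,2^{w-1})$-gadget, for every integer $w\ge2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:top}
For every integer $d\ge0$, there are a number $V>0$, a finite set $Z\subset[0,V]$ containing $0$, and a random sequence $\Gamma$ of fixed length, consisting of subsets of $Z$ with exactly $d+1$ points each, such that the following hold with $R=1+d/84$.
\begin{description}
\item[(S1)] The shortest tour of one server from $0$ that visits $\Gamma$ has expected length at most $V/R$.
\item[(S2)] In set chasing with fee $2V$, every deterministic player has expected cost at least $V$ on $\Gamma$, for every starting point in $Z$.
\end{description}
\end{lemma}

A \emph{plan} consists of widths $w_0,\dots,w_h\ge2$, where $h\ge0$, and quotas $q_1,\dots,q_h$, such that each triple $(q_i,w_{i-1},w_i)$ is of one of the two types in Lemma~\ref{lem:gadgets}. The plan uses
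\[
a=w_0-1\text{ light servers}\qquad\text{and}\qquad b=1+q_1+\dots+q_h\text{ heavy servers.}
\]
Fix a plan and let $k=a+b$. We choose the parameters from the top level downwards.

Apply Lemma~\ref{lem:top} with $d=w_h-1$ to obtain $V$, $Z$, $\Gamma$ and $R$, and let $m$ be the length of $\Gamma$. The home point of $Z$ is $0$. Set
\[
\Lambda=2V,\qquad \eps_h=\frac{V}{6Rm}.
\]
For $i=h,h-1,\dots,1$, take a $(q_i,w_{i-1},w_i)$-gadget with price $\eps_i/2$ and penalty $\Lambda$. Denote its point set by $A_i$ and its pairs by $(L^i_t,u^i_t)$ for $1\le t\le n_i$, and set
\[
\eps_{i-1}=\frac{\eps_i}{2n_i}.
\]
Let $A_0$ be any set of $a$ points. These are the home points of the light servers.

We call $A_0,\dots,A_h$ and $Z$ the \emph{regions}, and translate them so that any two are at distance at least $\Lambda$. Their union $X$ contains exactly $k$ home points. Let $\delta$ be the smallest distance between distinct points of $X$, and let $\Delta$ be its diameter. Finally, take any $\beta>0$ with
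\begin{equation}\label{eq:beta}
\beta\le\min\Bigl\{1,\frac{\eps_0}{2a\Delta}\Bigr\},
\end{equation}
and let $T=\lceil\Lambda/(\beta\delta)\rceil$. The set $X$ and the bound~\eqref{eq:beta} depend only on the plan.

A \emph{clause of level $i$} is a set of exactly $w_i$ points of $A_{i+1}\cup\dots\cup A_h\cup Z$. Algorithm~\ref{alg:phase} generates one phase. The sets of $\Gamma$ are clauses of level $h$. In line~\ref{line:recurse}, the set $L^i_t$ lies in $A_i$ and the added point does not, so their union is a clause of level $i-1$. We call the requests generated by $\expand(i,C)$ the \emph{block} of $C$.

\begin{algorithm}[ht]
\caption{One phase of requests}\label{alg:phase}
\begin{algorithmic}[1]
\State request the $k$ home points in a fixed order, and repeat this cycle $T$ times in total\label{line:prefix}
\State draw an independent copy $(S_1,\dots,S_m)$ of $\Gamma$
\For{$t=1,\dots,m$}
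  \State $\expand(h,S_t)$
\EndFor
\Statex
\Procedure{Expand}{$i,C$}
  \State let $p_1<\dots<p_{w_i}$ be the points of $C$
  \If{$i=0$}
    \State request $p_1,\dots,p_{w_0}$, and repeat this cycle $T$ times in total\label{line:base}
  \Else
    \For{$t=1,\dots,n_i$}
      \State $\expand\bigl(i-1,\;L^i_t\cup\{p_{u^i_t}\}\bigr)$\label{line:recurse}
    \EndFor
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}\label{sec:analysis}

We first prove the two lemmas. We then show that a phase has expected offline cost at most $7V/(6R)$ and expected online cost at least $V$.

\subsubsection{The Gadgets}

The exponentiating gadget comes from the following claim, in which the labels are binary words.

\begin{claim}\label{cl:cantor}
For every integer $d\ge0$ and every $G>0$, there are a finite set $A\subset[0,\infty)$ containing $0$ and pairs $(L_1,u_1),\dots,(L_n,u_n)$, with $L_t\subseteq A$, $|L_t|=d$ and $u_t\in\{0,1\}^d$, such that:
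\begin{enumerate}
\item[(a)] for every $u\in\{0,1\}^d$, some tour of one server from $0$, of length at most $1$, visits $L_t$ at step $t$ whenever $u_t\ne u$;
\item[(b)] every route of one server that visits $L_1,\dots,L_n$ has length at least $G$.
\end{enumerate}
\end{claim}

\begin{proof}
We use induction on $d$. For $d=0$, take $A=\{0\}$ and a single pair, consisting of the empty set and the empty word. The tour that stays at $0$ satisfies~(a). Property~(b) is vacuous, since no route visits the empty set.

For the step from $d$ to $d+1$, take $A$ and $(L_t,u_t)_{t\le n}$ for the parameters $d$ and $2G$. Let $D=\max A+2G$. The new point set is $A\cup(A+D)$, whose two parts are at distance $2G$. A \emph{round} consists of the $n$ pairs
\[
\bigl(L_t\cup\{D\},\;0u_t\bigr),\qquad t=1,\dots,n,
\]
followed by the $n$ pairs
\[
\bigl((L_t+D)\cup\{0\},\;1u_t\bigr),\qquad t=1,\dots,n.
\]
Here $0u_t$ and $1u_t$ denote concatenations. All these sets have exactly $d+1$ points. The new sequence consists of $M=\lceil2D\rceil$ rounds.

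Consider a label $0u$. In the first half of each round, the server follows the tour for $u$ in $A$. In the second half, it waits at $0$, which belongs to every set of that half. This visits all sets with labels other than $0u$, and the total length is at most $M$. For a label $1u$, the server first moves to $D$. It waits there in the first half of each round, follows the translated tour for $u$ in the second half, and returns to $0$ at the very end. The length is at most $M+2D\le2M$.

Now consider a route that visits all the sets, restricted to the steps of one round. There are three cases.
\begin{itemize}
\item It uses both $A$ and $A+D$. Then two consecutive positions are at distance at least $2G$.
\item It stays in $A$. Then it avoids $D$, so it visits $L_1,\dots,L_n$ in the first half of the round. Its length is at least $2G$ by induction.
\item It stays in $A+D$. Then it avoids $0$, and the same argument applies to the second half.
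\end{itemize}
The whole route thus has length at least $2GM$. Scaling all points by $1/(2M)$ gives (a) and~(b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadgets}]
For the second gadget, apply Claim~\ref{cl:cantor} with $d=w-1$ and $G=\Lambda/\eps$, and scale by $\eps$. The home point is $0$.

For the first gadget, let $\eta=\eps/4$ and $A=\{0,\eta,2\eta\}$, with home points $0$ and $\eta$. The sequence consists of $\lceil\Lambda/\eta\rceil$ repetitions of
\[
(\{0\},1),\quad(\{\eta\},2),\quad(\{2\eta\},3).
\]
Given a label, the two servers can occupy the points of the other two labels by moving one server at most $2\eta$. They stay there and return home at the end, which proves (G1). If at most two servers visit all three points of a repetition, then one of them moves at least $\eta$ within that repetition. This proves (G2).
\end{proof}

\subsubsection{The Top Level}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
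We use induction on $d$. For $d=0$, take $V=2$, $Z=\{0,1\}$ and $\Gamma=(\{0\},\{1\},\{0\})$. Both properties are immediate.

Given $V,Z,\Gamma,R$ for $d$, define
\[
s=\lceil6R\rceil,\qquad M=12s^2,\qquad V'=MV/2,\qquad Z'=Z\cup(Z+3V).
\]
Then $6R\le s\le7R$ and $Z'\subset[0,4V]\subset[0,V']$. The two \emph{sides} $Z$ and $Z+3V$ are at distance at least $2V$. Their \emph{base points} are $0$ and $3V$.

The sequence $\Gamma'$ has $M$ independent rounds. In each round, a fair coin selects one side as \emph{active}. We present a fresh copy of $\Gamma$ on that side, adding the base point of the other side to every set. All sets then have exactly $d+2$ points.

\emph{Proof of (S1).} The tour uses the side that is active less often, and the left side in case of a tie. It goes to the base point of this side and waits there whenever the other side is active. When its own side is active, it follows a shortest tour for the current copy of $\Gamma$. At the end, it returns to $0$. The right side is chosen with probability at most $1/2$, so the trips to and from the base point have expected total length at most $3V$.

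Let $Y$ be the difference between the numbers of rounds in which the two sides are active. Then $\E[Y^2]=M$ and $\E[Y^4]\le3M^2$. By H\"older's inequality,
\[
\E|Y|\ \ge\ \frac{\E[Y^2]^{3/2}}{\E[Y^4]^{1/2}}\ \ge\ \sqrt{M/3}\ =\ 2s.
\]
The chosen side is therefore active in $(M-\E|Y|)/2\le6s^2-s$ rounds in expectation. The copies of $\Gamma$ are independent of the coins, so the expected length of the tour is at most
\[
\frac VR\,(6s^2-s+3R)
\ \le\ \frac{6s^2V}{R}\Bigl(1-\frac1{12s}\Bigr)
\ \le\ \frac{V'}{R}\Bigl(1-\frac1{84R}\Bigr)
\ \le\ \frac{V'}{R+1/84}.
\]

\emph{Proof of (S2).} Fix a deterministic player with fee $2V'$. We charge each of its moves to the round in which it occurs. If the player quits, we also charge $2V$ to the current round and $V/2$ to each later round. These extra charges total at most $2V+MV/2\le2V'$, so the fee covers them.

It suffices to show that each round has expected charge at least $V/2$, conditioned on the earlier rounds. This holds by definition if the player has already quit. Otherwise, it is on one of the two sides, and this side becomes active with probability $1/2$. Condition on that event. As long as the player neither quits nor changes sides, it is chasing the current copy of $\Gamma$. Quitting and changing sides are each charged at least $2V$. Its behavior thus defines a player for $\Gamma$ with fee $2V$, whose cost is at most the charge of the round. By induction, the expected charge in this event is at least $V$.

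Summing over the rounds gives an expected cost of at least $MV/2=V'$.
\end{proof}

\subsubsection{Offline and Online Cost}

The offline solution places the $a$ light servers on $A_0$, places $q_i$ heavy servers on the home points of $A_i$ for $1\le i\le h$, and places the last heavy server on the home point of $Z$. We call the servers whose homes are in $A_i$ the \emph{servers of level $i$}.

\begin{lemma}\label{lem:complete}
Let $C$ be a clause of level $i$, and suppose that a server not belonging to the levels $0,\dots,i$ rests on a point of $C$. Then the block of $C$ can be served at cost at most $\eps_i$ by moving only the servers of levels $0,\dots,i$, which start and end at their home points.
\end{lemma}

\begin{proof}
For $i=0$, the $a$ light servers move to the other $a$ points of $C$ and return home after the block. By~\eqref{eq:beta}, this costs at most $2a\beta\Delta\le\eps_0$.

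For $i\ge1$, let $p_u$ be the occupied point of $C$. The servers of level $i$ follow the tour that (G1) provides for the label $u$. They take its $t$-th position just before the $t$-th recursive call and rest during that call. The clause of this call is occupied throughout: at $p_u$ if $u^i_t=u$, and at a point of $L^i_t$ otherwise. By induction, the lower levels serve its block at cost at most $\eps_{i-1}$. The total is at most $\eps_i/2+n_i\eps_{i-1}=\eps_i$.
\end{proof}

\begin{lemma}\label{lem:offline}
There is an offline solution for a phase that starts and ends at the home points and has expected cost at most $7V/(6R)$.
\end{lemma}

\begin{proof}
The requests in line~\ref{line:prefix} are free. The server in $Z$ then follows a shortest tour that visits $S_1,\dots,S_m$, resting on $S_t$ during the block of $S_t$. By (S1) and Lemma~\ref{lem:complete}, the expected cost is at most $V/R+m\eps_h=7V/(6R)$.
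\end{proof}

We turn to the online cost. A configuration is \emph{orderly} if all servers are in $X$, each region $A_i$ with $i\ge1$ contains at most $q_i$ heavy servers, and $Z$ contains at most one heavy server. A \emph{migration} is a move of a heavy server from one region to another. It costs at least $\Lambda$. Since the algorithm is lazy and all requests lie in $X$, an orderly configuration remains orderly until the next migration.

We say that a clause is \emph{touched} in its block if a heavy server is on a point of the clause immediately after some request of the block has been served.

\begin{lemma}\label{lem:sound}
Suppose that the block of a clause $C$ of level $i$ starts in an orderly configuration and contains no migration. If $C$ is not touched, then the algorithm pays at least $\Lambda$ during the block.
\end{lemma}

\begin{proof}
For $i=0$, all requests of the block are served by the $a$ light servers. Each of the $T$ cycles contains $a+1$ distinct points, so some light server serves two of them. The cost is at least $T\beta\delta\ge\Lambda$.

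Let $i\ge1$. Each recursive call starts in an orderly configuration and contains no migration. If the clause of some call is not touched in its own block, the lemma follows by induction. Otherwise, for each $t$, there is a moment in the $t$-th call at which a heavy server is on $L^i_t\cup\{p_{u^i_t}\}$. Since $C$ is not touched, that server is on $L^i_t\subseteq A_i$.

The heavy servers in $A_i$ are the same throughout the block, and there are at most $q_i$ of them. Their positions at these $n_i$ moments form a route that visits $L^i_1,\dots,L^i_{n_i}$. By (G2), they travel a total distance of at least $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:online}
For every deterministic lazy algorithm and every history preceding a phase, the expected cost of the phase is at least $V$.
\end{lemma}

\begin{proof}
The requests in line~\ref{line:prefix} are not random. If the algorithm pays at least $\Lambda=2V$ for them, we are done, so assume that it pays less.

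A cycle in which one server serves two different home points costs at least $\beta\delta$. As $T\beta\delta\ge\Lambda$, there is a cycle whose $k$ requests are served by $k$ different servers. By laziness, each home point holds exactly one server at the end of this cycle. That configuration is orderly, wherever the light servers are. A migration would cost $\Lambda$, so the configuration is still orderly at the end of line~\ref{line:prefix}.

We now define a player for set chasing on $Z$ with fee $\Lambda$. It starts at the position of the heavy server in $Z$, or at an arbitrary point of $Z$ if there is none. On seeing $S_t$, it simulates the algorithm on the block of $S_t$. If this block contains no migration and $S_t$ is touched, the player moves to a point of $S_t$ at which the first touch occurs. Otherwise it quits. The block is determined by $S_t$, so this is a valid deterministic player.

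Before the block in which the player quits, there is no migration. Hence the configuration stays orderly, and all touches are made by the single heavy server in $Z$. By the triangle inequality, the player travels no more than this server does in those blocks. If the player quits, then the algorithm pays at least $\Lambda$ in the block where this happens, either for a migration or by Lemma~\ref{lem:sound}.

The algorithm therefore pays at least as much as the player, whose expected cost is at least $V$ by (S2).
\end{proof}

Combining the two bounds gives the general form of our result.

\begin{theorem}\label{thm:plan}
For every plan and every $\beta>0$ satisfying~\eqref{eq:beta}, every randomized algorithm for $w_0-1$ servers of weight $\beta$ and $1+\sum_iq_i$ servers of weight $1$ on the line has competitive ratio at least $w_h/100$.
\end{theorem}

\begin{proof}
Consider $\nu$ independent phases and a $\rho$-competitive algorithm with additive constant $c$. After fixing the algorithm's random choices, Lemma~\ref{lem:online} applies to each phase. Hence $\E[\cost]\ge\nu V$, where the expectation is over both the requests and these choices. By Lemma~\ref{lem:offline}, we have $\E[\OPT]\le7\nu V/(6R)+c_0$, where $c_0$ is the cost of reaching the home points from the initial configuration. The requests do not depend on the algorithm, so
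\[
\nu V\le\rho\Bigl(\frac{7\nu V}{6R}+c_0\Bigr)+c .
\]
Letting $\nu\to\infty$ gives $\rho\ge6R/7$. Since $R\ge w_h/84$, we obtain $\rho\ge w_h/98$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:classes}]
For Theorem~\ref{thm:classes}, start with $w_0=a+1$ and use $b-1$ gadgets of the second type. The final width is $\varphi^{b-1}(a+1)$.

For Theorem~\ref{thm:main}, start with $w_0=2$, use the $(2,2,3)$-gadget, and then use $k-4$ gadgets of the second type. This plan has one light server and $1+2+(k-4)=k-1$ heavy servers. Its final width is $\varphi^{k-4}(3)$, and the iterates of $3$ under $\varphi$ are
\[
3,\quad4,\quad8,\quad128,\quad2^{127},\quad\dots
\]
We have $\varphi^j(3)\ge2\tow(j)$ for all $j\ge0$. This is clear for $j\le1$, and it follows for larger $j$ from $2^{2x-1}\ge2\cdot2^x$ for $x\ge2$. Theorem~\ref{thm:plan} now gives the bound $\tow(k-4)/50$.
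\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Take $w_0=2$, the $(2,2,3)$-gadget, and $k-3$ gadgets of the second type. This plan has $k$ heavy servers. Omit the light server and the region $A_0$, and let $T=\lceil\Lambda/\delta\rceil$. In line~\ref{line:base}, issue the two-point set $C$ itself as a single request.

The case $i=0$ of Lemma~\ref{lem:complete} now holds with cost zero. The case $i=0$ of Lemma~\ref{lem:sound} is vacuous, because serving $C$ means touching it. The rest of the analysis is unchanged, with $\delta$ in place of $\beta\delta$. The competitive ratio is at least $\varphi^{k-3}(3)/100\ge\tow(k-3)/50$.
\end{proof}

\section{Conclusion and Upper Bounds}

The weighted $k$-server problem has no elementary competitive ratio, and neither randomization nor restricting to two weights on the line changes this. In particular, the exponential bound for the $k$-taxi problem has no counterpart for weighted servers. We have proved lower bounds only. Our arguments do not show that a finite ratio is achievable, and we have not optimized the additive constant in the height of the tower.

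The instances have extreme parameters, and this is unavoidable. Ignoring the weights gives a $(k/\beta)$-competitive algorithm by~\cite{CKZ26}, so the lower bound can only hold when $1/\beta$ is itself of tower size. Likewise, on $n$ points the problem is a metrical task system with $n^k$ states, and so it has a randomized $O(k^2\log^2n)$-competitive algorithm~\cite{BCLL21}. The set $X$ behind Theorem~\ref{thm:main} has $n=O(2^{w_h})$ points. In these terms, $\log^*n+O(1)$ servers already force a ratio of $\Omega(\log n)$.

Finally, the height of the tower in Theorem~\ref{thm:classes} is governed by the number of heavy servers. The construction gives only a linear bound when there is one heavy server and $k-1$ equal light ones. It would be interesting to know whether this case has an exponential deterministic ratio and a polynomial randomized ratio on all metrics. If so, making one server heavier and making one server lighter would have entirely different effects on the $k$-server problem.

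\appendix

\section{Example of a Gadget}\label{sec:example}

We illustrate how sets of two points distinguish four labels. Fix an integer $G\ge1$, let $D=G+1$, and take the points $0,1,D,D+1$. A round alternates $G$ times between the first two rows of the table, and then $G$ times between the last two rows. The sequence has $M$ rounds.

\begin{center}
\begin{tabular}{c|c|c|c}
& & \multicolumn{2}{c}{position of a server that may skip this label}\\
label & set & first half of a round & second half of a round\\ \hline
$00$ & $\{1,\;D\}$ & $0$ & $0$\\
$01$ & $\{0,\;D\}$ & $1$ & $0$\\
$10$ & $\{D+1,\;0\}$ & $D$ & $D$\\
$11$ & $\{D,\;0\}$ & $D$ & $D+1$
\end{tabular}
\end{center}

Each of the four tours from $0$ has length at most $2M+2D$. A server that skips nothing pays at least $G$ in every round: it crosses between $\{0,1\}$ and $\{D,D+1\}$, or it alternates within one of these pairs. For $M\ge D$, the two costs differ by a factor of at least $G/4$. Adding the point $p_u$ to the set with label $u$ thus turns clauses of width $3$ into a clause of width $4$.

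\end{document}
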